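\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{natbib}
\usepackage[a4paper,left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}{Remark}
\newtheorem{asp}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\cube}{\{-1,1\}^p}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}
\allowdisplaybreaks

\begin{document}

\begin{center}
{\bf\LARGE Optimal Estimation of the Sherrington--Kirkpatrick\\[4pt] Model at Every Temperature}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study estimation of the Sherrington--Kirkpatrick spin glass on $p$ spins from $n$ independent configurations, at an arbitrary fixed temperature. At low temperature, the known guarantees for polynomial-time methods require far more observations than the model has parameters. We start from a regularized estimator of the local fields and de-bias it, so that the error in every energy difference is a sum of centered averages up to a term of third order. The resulting estimator is computable in polynomial time, and its expected total variation error is $O(p/\sqrt n)$ as soon as $n\ge p^2\exp(C\sqrt{\log p})$. We prove a matching lower bound for all estimators at every temperature. Up to a factor $n^{o(1)}$, the same rate holds for the response of the system to cooling and to arbitrary interventions. We also show that couplings with random signs are recovered exactly from $p^{1+o(1)}$ observations, and that this exponent is optimal.
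\end{abstract}

\section{Introduction}

Ising models are a standard description of dependent binary data in physics, neuroscience and biology; see \cite{lokhov2018} for applications. Most theory for estimating them assumes that the width, that is, the largest $\ell_1$-norm of a row of the coupling matrix, is bounded. This excludes systems in which every pair of variables interacts weakly. The basic example is the spin glass of \cite{sk1975}, the SK model for short. It has $p$ spins and independent Gaussian couplings of variance $\beta^2/p$, where $\beta$ is the inverse temperature, so its width is of order $\beta\sqrt p$. In this paper we determine how accurately the SK model can be estimated in polynomial time from $n$ independent observations, for every fixed $\beta>0$.

Without computational constraints, any Ising model can be estimated with total variation error $O(p/\sqrt n)$ by a minimum distance method \citep{devroye2020}. No efficient implementation of that method is known. Efficient procedures instead regress each spin on the others. At high temperature, functional inequalities convert the errors of these regressions into a bound for the joint distribution. Such inequalities are not available in the spin glass phase, which for zero external field is the range $\beta>1$. It has remained open whether the rate $p/\sqrt n$ can be attained efficiently there, and whether it is the best rate when the couplings are random.

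The difficulty is that the Gibbs measure is a nonlinear function of all the parameters. A fitted model may describe the observed configurations well and still put most of its mass on configurations that were never observed. To exclude this, the error in the fitted energy has to be controlled at every configuration. Even an optimal norm bound for each regression controls it only at the level $p^2/\sqrt n$, which calls for about $p^4$ observations.

Our use of de-biasing follows \cite{krampe2023}, who study impulse responses of high-dimensional vector autoregressions. These are also nonlinear functions of a large coefficient matrix, and the delta method fails for them. Those authors express each response as a linear parameter, de-bias a regularized estimator by means of rotated regressors, and treat separately a product of two estimation errors that would otherwise grow with the dimension. Our argument has three steps. First, we express the response of the energy to flipping any set of spins as a linear function of the regression coefficients. Second, we de-bias a regularized estimator of these coefficients, using an estimating equation whose mean has no quadratic term. Third, we make the remaining product of errors centered by computing its factors from different subsamples, a device due to \cite{newey2018}. The error in each energy response then has a small exponential moment, which is enough to control the Gibbs measure. Two variance inequalities complete the argument. They hold for every Ising model, with constants that depend only on the spectral norm of the coupling matrix.

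In this way we obtain an expected total variation error of order $p/\sqrt n$ for $n\ge p^2\exp(C\sqrt{\log p})$, and we show that no estimator improves on it by more than a constant factor. The number of observations needed for a small error $\varepsilon$ is therefore $p^{2+o(1)}/\varepsilon^2$. It is of exact order $p^2/\varepsilon^2$ when $\varepsilon\le\exp(-C\sqrt{\log p})$. For larger $\varepsilon$ our two bounds differ by a factor of at most $\exp(O(\sqrt{\log p}))$, which we have not removed.

Two lines of earlier work are close to ours. The first concerns models of bounded width; see \cite{bresler2015}, \cite{vuffray2016}, \cite{klivans2017} and \cite{wu2019}. These guarantees are at least exponential in the width, and hence in $\sqrt p$ for the SK model. The estimating equation that we use is the interaction screening equation of \cite{vuffray2016}.

The second line concerns dense models. \cite{chatterjee2007} estimates $\beta$ from one observation when the couplings are known up to scale. For unknown couplings, \cite{anari2024} obtain polynomial bounds for small $\beta$, and \cite{gaitonde2024} extend the range within the high temperature phase. \cite{daskalakis2025} derive optimal or nearly optimal total variation rates for pseudo-likelihood estimators. For unbounded width they assume a modified logarithmic Sobolev inequality, which is known for the SK model only at high temperature. The closest result is that of \cite{chandrasekaran2025}, who showed that the SK model can be learned in polynomial time for all $\beta\le\sqrt{\log p}$. Their analysis gives an entrywise error that decays like $n^{-1/4}$. It therefore needs at least of order $p^2$ observations to resolve couplings of size $p^{-1/2}$, and a much higher power of $p$ for total variation. We use their observation that the local fields have light tails at every temperature. For fixed $\beta$ we reduce the two sample sizes to $p^{1+o(1)}$, in the case of couplings with random signs, and to $p^{2+o(1)}$. Both exponents are optimal.

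Section~\ref{sec.model} sets up the model. Section~\ref{sec.reg} treats the regularized estimator and exact recovery. In Section~\ref{sec.de} we construct the de-biased estimators and bound their errors. Section~\ref{sec.gibbs} contains the main results on the Gibbs measure, including the lower bound, and Section~\ref{sec.conc} concludes. All proofs are collected in the Appendix.

We write $\|\cdot\|$ for the Euclidean norm of a vector and for the spectral norm of a matrix. Total variation distance and Kullback--Leibler divergence are denoted by $\TV$ and $\KL$. For a measure $\nu$ on $\cube$ we put $\nu[f]=\sum_x\nu(x)f(x)$, where any estimator appearing in $f$ is held fixed. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on the parameters $\beta$ and $\gamma$ of Assumption~\ref{ass1} and may change from line to line. We set
\[
\ell_n=\exp\big(\sqrt{\log n}\big),\qquad \rho=\sqrt{p/n},
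\]
and write $a\prec b$ if $a\le\ell_n^{C}b$. This relation absorbs constants and powers of $\log n$, and $\ell_n^C=n^{o(1)}$.

\section{Model Framework}\label{sec.model}

Let $p\ge2$, let $J$ be a symmetric $p\times p$ matrix with zero diagonal, and let $b\in\R^p$. The energy and the Gibbs measure on $\cube$ are
\begin{equation}\label{eq.model}
H(x)=\sum_{i<j}J_{ij}x_ix_j+\sum_ib_ix_i,\qquad \mu(x)\propto e^{H(x)}.
\end{equation}
The matrix $J$ is drawn once. Given $J$, we observe independent configurations $X_1,\dots,X_n$ with law $\mu$. The symbols $P$ and $E$ refer to the joint law of $J$ and the configurations, and $E_J$ is the conditional expectation given $J$.

The local field at site $i$ is $h_i(x)=b_i+\sum_jJ_{ij}x_j$. It does not depend on $x_i$, and the conditional probability of $x_i$ given the other spins is $e^{x_ih_i}/(2\cosh h_i)$. Let $W_i(x)$ be the vector $x$ with its $i$th entry replaced by one, and let $\theta_i$ be the $i$th row of $J$ with its $i$th entry replaced by $b_i$. Then $h_i=\theta_i^\top W_i$. Define
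\[
Z_i(x)=x_iW_i(x),\qquad w_i=\exp(-\theta_i^\top Z_i),\qquad \Sigma_i=\mu[Z_iZ_i^\top],\qquad \Gamma_i=\mu[w_iZ_iZ_i^\top].
\]
Both matrices are invertible because $\mu$ has full support. The product $\mu(x)w_i(x)$ does not depend on $x_i$, whereas $Z_i$ changes sign when $x_i$ is flipped. Hence
\begin{equation}\label{eq.odd}
\mu[w_if(Z_i)]=0\quad\text{for every odd function } f.
\end{equation}
The case $f(z)=z$ is the interaction screening equation. Given the other spins, the conditional means of $w_i$ and $w_i^2$ are $\sech h_i$ and $1$. In terms of the standardized regressors $Y_i=\Sigma_i^{-1/2}Z_i$, this gives
\begin{equation}\label{eq.white}
\mu[w_i^2]=1,\qquad \mu[w_i^2Y_iY_i^\top]=I_p,\qquad G_i:=\Sigma_i^{-1/2}\Gamma_i\Sigma_i^{-1/2}=\mu[\sech(h_i)Y_iY_i^\top].
\end{equation}

We call $\Psi(x,y)=H(x)-H(y)$ an energy response. It is the effect on the log-probability of flipping, in the configuration $y$, all spins at which $x$ and $y$ differ. Since $H$ is quadratic,
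\begin{equation}\label{eq.response}
\Psi(x,y)=\sum_{i=1}^pc_i(x,y)^\top\theta_i,\qquad c_i(x,y)=\frac{x_i-y_i}{2}\big(W_i(x)+W_i(y)\big).
\end{equation}
For any fixed $y$, the responses $\Psi(\cdot,y)$ determine $\mu$.

We divide the first $3m$ observations into three subsamples of size $m=\lfloor(n-1)/3\rfloor$, with empirical measures $\hat\mu_1,\hat\mu_2,\hat\mu_3$. The observation $X_n$ is kept aside as a reference configuration.

\section{Regularized Estimators of the Couplings}\label{sec.reg}

This section gives an initial estimator of the vectors $\theta_i$, under the following conditions.

\begin{asp}\label{ass1}{~}
\begin{enumerate}[(i)]
\item The variables $J_{ij}$, $i<j$, are independent, and $E\exp(tJ_{ij})\le\exp(t^2\beta^2/(2p))$ for some $\beta>0$ and all $t\in\R$.
\item The vector $b$ is nonrandom, and $\max_i|b_i|\le\gamma$.
\item $n\ge p\,\ell_n^{C_1}$ for a sufficiently large constant $C_1=C_1(\beta,\gamma)$.
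\end{enumerate}
\end{asp}

Part (i) covers the SK model, in which $J_{ij}\sim\mathcal N(0,\beta^2/p)$. It also covers the model with random signs, in which $J_{ij}$ is uniform on $\{-\beta/\sqrt p,\beta/\sqrt p\}$. The size of $\beta$ is not restricted, and nothing is assumed about mixing or decay of correlations. Part (iii) holds if $n\ge p\exp(C\sqrt{\log p})$ for a suitable $C$.

Because the rows of $J$ are dense, we regularize by bounding the fitted fields. Let $B=(13+2\gamma+2\beta^2)\sqrt{\log n}$, and let $\hat\theta_i^{(re)}$ solve the convex program
\begin{equation}\label{eq.reg}
\min_{\vartheta\in\R^p}\ \hat\mu_1\big[\exp(-\vartheta^\top Z_i)\big]\quad\text{subject to}\quad|\vartheta^\top Z_i(X_t)|\le B+1,\quad t=1,\dots,m.
\end{equation}
Only upper bounds on $\beta$ and $\gamma$ are needed to compute it. Its standardized error is $\delta_i=\Sigma_i^{1/2}(\hat\theta_i^{(re)}-\theta_i)$.

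\begin{thm}\label{thm.reg}
Under Assumption~\ref{ass1}, with probability at least $1-C/n$, we have for all $i$
\[
\|\delta_i\|\prec\sqrt{p/n}\qquad\text{and}\qquad\sum_{j\ne i}\big(\hat\theta^{(re)}_{ij}-J_{ij}\big)^2\prec p/n .
\]
\end{thm}

In the model with random signs, repeated rounding removes the error entirely. Suppose that $a=\beta/\sqrt p$ is known. For row $i$, start from $u^{(0)}=0$ and put $d_k=2^{-k}pa$. At step $k=0,1,\dots$, solve \eqref{eq.reg} under the additional constraint $\sum_{j\ne i}|\vartheta_j-u_j^{(k)}|\le d_k$. Then let $u_j^{(k+1)}$, $j\ne i$, be a point of $\{-a,a\}$ nearest to the $j$th entry of the solution. Return $u^{(k)}$ for the first $k$ with $d_k<2a$.

\begin{thm}\label{thm.exact}
Consider the model with random signs. Under Assumption~\ref{ass1}, this procedure returns $J$ with probability at least $1-C/n$. Conversely, every procedure that returns $J$ with probability at least $1/2$ needs $n\ge p/2-1$.
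\end{thm}

\section{De-Biased Estimators of Energy Responses}\label{sec.de}

Gaussian couplings cannot be recovered exactly, so we have to follow how the errors accumulate in \eqref{eq.response}. That sum has $p$ terms, and the standardized coefficient vectors $\Sigma_i^{-1/2}c_i$ have length up to about $\sqrt p$. A part of the estimation error about which we know only a norm bound is therefore multiplied by $p^{3/2}$. For $n$ near $p^2$ we have $\rho\approx p^{-1/2}$, so such a part has to be of order $\rho^3$. Linearizing the regularized estimator leaves a remainder of order $\rho^2$, which is too large for this argument.

\subsection{De-Biased Local Fields}

We add to the regularized estimator an average of rotated regressors multiplied by residual weights. Let $\hat w_i=\exp(-Z_i^\top\hat\theta_i^{(re)})$ and define
\begin{equation}\label{eq.de}
\hat\Gamma_i=\hat\mu_2\big[\hat w_iZ_iZ_i^\top\big],\qquad
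\hat\theta_i^{(de)}=\hat\theta_i^{(re)}+\hat\mu_3\big[\hat w_i\,\hat\Gamma_i^{-1}Z_i\big].
\end{equation}
If $\hat\Gamma_i$ is singular, we put $\hat\theta_i^{(de)}=\hat\theta_i^{(re)}$. Two terms of second order could arise in \eqref{eq.de}. The first would come from the curvature of the estimating equation. It is absent, because \eqref{eq.odd} gives $\mu[\hat w_iY_i]=-\mu[w_iY_i\sinh(\delta_i^\top Y_i)]$ and the expansion of $\sinh$ has no quadratic term. The second is the product of the errors of $\hat\Gamma_i$ and $\hat\theta_i^{(re)}$. It is present, but it is centered given the first subsample. To make this precise we strengthen the condition on the sample size.

\begin{asp}\label{ass2}
$n\ge p^2\ell_n^{C_2}$ for a sufficiently large constant $C_2=C_2(\beta,\gamma)\ge C_1$.
\end{asp}

This holds if $\sqrt{\log n}\ge C_2+\sqrt{2\log p}$, and hence if $n\ge p^2\exp(C\sqrt{\log p})$ for a suitable $C$. Write $\hat G_i=\Sigma_i^{-1/2}\hat\Gamma_i\Sigma_i^{-1/2}$.

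\begin{thm}\label{thm.exp}
Under Assumptions~\ref{ass1} and~\ref{ass2}, with probability at least $1-C/n$, we have for all $i$
\begin{align*}
\Sigma_i^{1/2}\big(\hat\theta_i^{(de)}-\theta_i\big)={}&(\hat\mu_3-\mu)\big[w_iG_i^{-1}Y_i\big]+(\hat\mu_3-\mu)\big[(\hat w_i\hat G_i^{-1}-w_iG_i^{-1})Y_i\big]\\
&+(\hat\mu_2-\mu)\big[\hat w_i(\delta_i^\top Y_i)G_i^{-1}Y_i\big]+\Delta_i,\qquad\text{where }\|\Delta_i\|\prec\rho^3 .
\end{align*}
\end{thm}

\subsection{De-Biased Energy Responses}

Inserting \eqref{eq.de} into \eqref{eq.response} gives the estimator and its error,
\[
\hat\Psi^{(de)}(x,y)=\sum_ic_i(x,y)^\top\hat\theta_i^{(de)},\qquad D(x,y)=\hat\Psi^{(de)}(x,y)-\Psi(x,y).
\]
The leading term of $D(x,y)$ is an average of $m$ centered variables with variance
\[
\sigma^2(x,y)=\mu\Big[\Big(\sum_iw_i\,c_i(x,y)^\top\Gamma_i^{-1}Z_i\Big)^2\Big],
\]
where $x$ and $y$ are held fixed. The $p$ regressions use the same data, so their contributions to this sum are dependent. Lemma~\ref{lem.var}(ii) shows that, up to a factor depending on $\|J\|$, the variance is no larger than if they were uncorrelated. This leads to the main result of the section.

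\begin{thm}\label{thm.resp}
Let Assumptions~\ref{ass1} and~\ref{ass2} hold. There is an event $\mathcal G$, determined by $J$ and the three subsamples, with $P(\mathcal G)\ge1-C/n$ and the following properties.
\begin{enumerate}[(i)]
\item For all $x,y\in\cube$ and all $\tau\ge1$ with $n\ge\tau^2p^2\ell_n^{C_2}$,
\[
E_J\big[\ind_{\mathcal G}\{\cosh(\tau D(x,y))-1\}\big]\le C\tau^2\,\frac{\sigma^2(x,y)+p^2}{n}.
\]
\item On $\mathcal G$ we have $\max_{x,y}\sigma^2(x,y)\prec p^2$.
\end{enumerate}
Moreover, $E\sigma^2(X,X')\le Cp^2$ if $X$ and $X'$ are independent draws from $\mu$ given $J$.
\end{thm}

Part (i) holds for every pair of configurations, however small their probabilities under $\mu$ may be.

\section{Estimation of the Gibbs Measure}\label{sec.gibbs}

\subsection{The Observed System}

The estimator of $\mu$ is computed as follows.
\begin{enumerate}
\item[] {\it Step 1:} For $i=1,\dots,p$, compute $\hat\theta_i^{(re)}$ from \eqref{eq.reg}.
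\item[] {\it Step 2:} For $i=1,\dots,p$, compute $\hat\theta_i^{(de)}$ from \eqref{eq.de}.
\item[] {\it Step 3:} With $y=X_n$, return the Ising model $\hat\mu^{(de)}$ with parameters
\[
\hat J_{ij}=\tfrac12\big(\hat\theta_{ij}^{(de)}+\hat\theta_{ji}^{(de)}\big),\quad i\ne j,\qquad
\hat b_i=\hat\theta_{ii}^{(de)}+\tfrac12\sum_{j\ne i}\big(\hat\theta_{ij}^{(de)}-\hat\theta_{ji}^{(de)}\big)y_j .
\]
\end{enumerate}
Expanding \eqref{eq.response} shows that the energy $\hat H$ of this model equals $\hat\Psi^{(de)}(\cdot,X_n)$ up to an additive constant.

\begin{thm}\label{thm.main}
Under Assumptions~\ref{ass1} and~\ref{ass2}, with $\mathcal G$ as in Theorem~\ref{thm.resp},
\[
E\big[\ind_{\mathcal G}\KL(\mu\,\|\,\hat\mu^{(de)})\big]\le C\frac{p^2}{n}\qquad\text{and}\qquad E\,\TV(\mu,\hat\mu^{(de)})\le C\frac{p}{\sqrt n}.
\]
In particular, $n\ge Cp^2\max\{\varepsilon^{-2},\exp(C\sqrt{\log p})\}$ observations suffice for an expected total variation error of at most $\varepsilon$.
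\end{thm}

\begin{rmk}
The method solves $p$ convex programs and $p$ linear systems, and it evaluates no partition function. Exact minimization is not needed. The analysis of Steps 2 and 3 uses $\hat\theta_i^{(re)}$ only through the three bounds of Lemma~\ref{lem.pilot}, which remain valid for any point within distance $1/n$ of the minimizer. On the event used there, the objective is strongly convex on the feasible set with modulus $n^{-O(1)}$, so the ellipsoid method finds such a point in time polynomial in $n$. Likewise, the proof of Theorem~\ref{thm.exact} tolerates an error of $1/n$ in the objective. The output is a list of parameters. Sampling from the fitted model is a different task, on which we make no claim; see \cite{risteski2026}.
\end{rmk}

\subsection{Responses to Interventions}

One may also ask how the system behaves under conditions in which it was not observed. For $\tau\ge1$ and a function $V:\cube\to[-\infty,\infty)$ that is finite somewhere, let
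\[
\mu_{\tau,V}\propto\exp(\tau H+V),\qquad\hat\mu_{\tau,V}\propto\exp(\tau\hat H+V).
\]
This covers cooling, changes of the external field, and clamping any set of spins. The measure $\mu_{\tau,V}$ can be concentrated on a set of exponentially small probability under $\mu$, so a total variation bound for $\mu$ does not by itself say anything about it.

\begin{thm}\label{thm.int}
Let Assumption~\ref{ass1} hold, let $\tau\ge1$ and $n\ge\tau^2p^2\ell_n^{C_2}$. Then, uniformly over all $V$ that do not depend on the observations,
\[
E\,\TV(\mu_{\tau,V},\hat\mu_{\tau,V})\prec\tau p/\sqrt n .
\]
\end{thm}

\subsection{A Lower Bound}

The minimax lower bound of \cite{devroye2020} is a statement about the least favorable couplings. It does not exclude a faster rate for typical SK couplings. The next theorem does.

\begin{thm}\label{thm.lower}
Let the $J_{ij}$, $i<j$, be independent $\mathcal N(0,\beta^2/p)$ variables with $\beta>0$, and let $b$ be known, with $\max_i|b_i|\le\gamma$. There are constants $c>0$ and $p_0$, depending only on $\beta$ and $\gamma$, such that for all $p\ge p_0$, all $n\ge1$ and every estimator $\hat\nu$ with values in the probability measures on $\cube$,
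\[
E\,\TV(\mu,\hat\nu)\ge c\,\frac{p}{p+\sqrt n}.
\]
\end{thm}

An expected error $\varepsilon\le c/2$ thus requires $n\ge c^2p^2/(4\varepsilon^2)$. By Theorems~\ref{thm.main} and~\ref{thm.lower}, the smallest expected error in the SK model is of exact order $p/\sqrt n$ under Assumption~\ref{ass2}, at every temperature, and it is attained in polynomial time.

\section{Conclusion}\label{sec.conc}

We have shown that the spin glass transition affects neither the optimal rate for estimating the SK model nor the possibility of attaining it efficiently. The proof controls each energy response by de-biasing and uses no information about the geometry of the Gibbs measure. Some questions remain. We do not know whether the factor $\ell_n^{C_2}$ in Assumption~\ref{ass2} can be replaced by a constant, or whether the uncorrected estimator also attains the optimal rate. Spin glasses with interactions of order three or more need a further idea, because Lemma~\ref{lem.pilot} requires $n$ to exceed the square of the number of regressors.

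\section*{Appendix}
\subsection*{Auxiliary results and proofs}

Let $N_0=\{x:\max_i|h_i(x)|>B\}$ and $\mathcal D=\{\|J\|\le B,\ \mu(N_0)\le n^{-10}\}$. The event $\mathcal D$ depends on $J$ only. The treatment of the local fields in the first lemma follows the idea of \cite{chandrasekaran2025}.

\begin{lem}\label{lem.dis}
Let Assumption~\ref{ass1}(i),(ii) hold. For every $k>0$, the quantities $E\mu[\cosh^kh_i]$ and $E\exp(k\|J\|)$ are bounded by constants depending only on $k,\beta,\gamma$. If $n\ge\max(p,3)$, then $P(\mathcal D)\ge1-2/n$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem.dis}]
Let $\nu$ be the Gibbs measure of the system with spin $i$ removed. It is independent of the $i$th row of $J$. Under $\mu$, the other spins take the value $z$ with probability $\nu(z)\cosh h_i(z)/\nu[\cosh h_i]\le\nu(z)e^{|h_i(z)|}$. Hence, for $t\ge0$,
\[
E\mu\big[e^{t|h_i|}\big]\le\max_zEe^{(t+1)|h_i(z)|}\le2\exp\big((t+1)\gamma+(t+1)^2\beta^2/2\big).
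\]
This bounds $E\mu[\cosh^kh_i]$. With $t=\sqrt{\log n}\ge1$ it gives $E\mu(|h_i|>B)\le2\exp(2t^2\gamma+2t^2\beta^2-tB)=2n^{-13}$. So $E\mu(N_0)\le n^{-11}$, and $P(\mu(N_0)>n^{-10})\le1/n$.

For a unit vector $u$, the variable $u^\top Ju$ is sub-Gaussian with variance proxy $2\beta^2/p$. The norm $\|J\|$ is at most twice the maximum of $|u^\top Ju|$ over a $1/4$-net of the sphere, which can be chosen with at most $9^p$ points. Thus $P(\|J\|>t)\le2\cdot9^p\exp(-pt^2/(16\beta^2))$. This bounds $E\exp(k\|J\|)$ uniformly in $p$. Since $B\ge8\beta\sqrt{\log n}$, it also gives $P(\|J\|>B)\le2(9/n^4)^p\le1/n$.
\end{proof}

The next lemma holds for every Ising model. Put
\[
r_j=\sech h_j,\qquad\kappa_j=\mu[r_j^2],\qquad\xi_j=x_j-\tanh h_j,\qquad\xi=(\xi_1,\dots,\xi_p)^\top .
\]
The use of the conditionally centered spins $\xi_j$ under a spectral norm condition goes back to \cite{chatterjee2007}.

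\begin{lem}\label{lem.var}
There is an absolute constant $C_0$ such that, for all $J$ and $b$, the following statements hold with $L=\exp(C_0(1+\|J\|))$.
\begin{enumerate}[(i)]
\item For $v\in\R^p$,
\[
\mu[(v^\top\xi)^2]\le L\|v\|^2,\qquad\mu[(v^\top\xi)^4]\le L\|v\|^4,\qquad\sum_j\kappa_jv_j^2\le L\var_\mu(v^\top x).
\]
\item If each $g_i$ is an affine function of $(x_j)_{j\ne i}$, then $\mu[(\sum_ix_iw_ig_i)^2]\le L\sum_i\mu[g_i^2]$.
\item $\max_x\|Y_i(x)\|^2\le L\sum_j\kappa_j^{-1}$.
\item $\sum_i\tr(G_i^{-2})\le LQ^2$, where $Q=\sum_j\mu[\cosh^2h_j]$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem.var}]
Let $K=\|J\|$ and $L_0=1+K+4K^2e^{4K}$. We have $|J_{ij}|\le K$ and $\sum_jJ_{ij}^2\le K^2$. Call a matrix $M$ admissible if $M_{ij}=J_{ij}e^{t_{ij}}$ with $|t_{ij}|\le4|J_{ij}|$ for all $i,j$. Then $|M_{ij}-J_{ij}|\le4e^{4K}J_{ij}^2$, so all absolute row and column sums of $M-J$ are at most $4K^2e^{4K}$. Hence $\|M\|\le L_0-1$ for every admissible $M$.

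(i) Let $\partial_jf$ be half the difference between the values of $f$ at $x_j=1$ and at $x_j=-1$. Conditioning on the other spins gives $\mu[\xi_jf]=\mu[r_j^2\partial_jf]$. By the mean value theorem, $\partial_j\tanh h_k(x)=J_{jk}\sech^2u$ for some $u$ with $|u-h_k(x)|\le2|J_{jk}|$. Since $\log\cosh$ is $1$-Lipschitz, $\partial_j\tanh h_k=M_{jk}r_k^2$ with an admissible matrix $M=M(x)$. Put $S=v^\top\xi$ and $\bar v=(r_k^2v_k)_k$. The vector $\nabla S=(\partial_jS)_j$ then equals $v-M\bar v$, and
\[
\mu[S^2]=\mu[\bar v^\top\nabla S]\le\sum_j\kappa_jv_j^2+(L_0-1)\mu[\|\bar v\|^2]\le L_0\sum_j\kappa_jv_j^2\le L_0\|v\|^2 .
\]
Also $\mu[S]=0$ and $\mu[S\,v^\top x]=\sum_j\kappa_jv_j^2$. The Cauchy--Schwarz inequality now yields
\begin{equation}\label{eq.curv}
\sum_j\kappa_jv_j^2\le L_0\var_\mu(v^\top x).
\end{equation}
Finally, $\|\nabla S\|\le L_0\|v\|$ and $|\partial_j(S^3)|\le3|\partial_jS|(|S|+2|\partial_jS|)^2$. Therefore
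\[
\mu[S^4]=\mu\Big[\sum_j\bar v_j\partial_j(S^3)\Big]\le3L_0\|v\|^2\mu\big[(|S|+2L_0\|v\|)^2\big]\le30L_0^3\|v\|^4 .
\]

(ii) The diagonal terms are $\mu[w_i^2g_i^2]=\mu[g_i^2]$. Fix $i\ne j$ and condition on the remaining $p-2$ spins. Write
\[
h_i=u+J_{ij}x_j,\quad h_j=u'+J_{ij}x_i,\quad g_i=\bar g_i+\alpha_{ij}x_j,\quad g_j=\bar g_j+\alpha_{ji}x_i,
\]
where $\alpha_{ij}$ is the coefficient of $x_j$ in $g_i$. The conditional probability of $(x_i,x_j)$ is $\exp(J_{ij}x_ix_j+ux_i+u'x_j)/(4A_{ij})$, with
\[
A_{ij}=\cosh J_{ij}\cosh u\cosh u'+\sinh J_{ij}\sinh u\sinh u'.
\]
Its product with $x_iw_ix_jw_j$ equals $(x_ix_j\cosh J_{ij}-\sinh J_{ij})/(4A_{ij})$. Summing over the four values of $(x_i,x_j)$, we obtain
\begin{equation}\label{eq.cross}
\mu[x_iw_ig_i\,x_jw_jg_j]=\mu\Big[\frac{\alpha_{ij}\alpha_{ji}\cosh J_{ij}-\bar g_i\bar g_j\sinh J_{ij}}{A_{ij}}\Big].
\end{equation}
At every configuration, $|\log(A_{ij}r_ir_j)|\le3|J_{ij}|$. Hence $\sinh(J_{ij})/A_{ij}=M'_{ij}r_ir_j$ with an admissible matrix $M'=M'(x)$, and $\cosh(J_{ij})/A_{ij}\le e^{4K}r_ir_j$. Substitute $\bar g_i=g_i-\alpha_{ij}x_j$ and $\bar g_j=g_j-\alpha_{ji}x_i$, and put $U_{ij}=|\alpha_{ij}|r_j$. The sum of \eqref{eq.cross} over $i\ne j$ is then at most
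\[
\mu\Big[\Big|\sum_{i\ne j}M'_{ij}r_ig_i\,r_jg_j\Big|+2e^{4K}\sum_{i\ne j}|J_{ij}g_i|U_{ji}+2e^{4K}\sum_{i\ne j}U_{ij}U_{ji}\Big].
\]
Using $\|M'\|\le L_0$ and $2|J_{ij}g_i|U_{ji}\le J_{ij}^2g_i^2+U_{ji}^2$, we bound this by
\[
(L_0+K^2e^{4K})\sum_i\mu[g_i^2]+3e^{4K}\sum_{i\ne j}\kappa_j\alpha_{ij}^2 .
\]
By \eqref{eq.curv}, $\sum_{j\ne i}\kappa_j\alpha_{ij}^2\le L_0\mu[g_i^2]$, which proves (ii).

(iii) Let $g=v^\top W_i$. By \eqref{eq.curv}, for every $x$,
\[
|g(x)|\le|\mu[g]|+2\sum_{j\ne i}|v_j|\le|\mu[g]|+2\Big(L_0\var_\mu(g)\sum_j\kappa_j^{-1}\Big)^{1/2}.
\]
Thus $(v^\top Z_i(x))^2\le(1+4L_0\sum_j\kappa_j^{-1})\,v^\top\Sigma_iv$ for all $v$. Since $\kappa_j\le1$, this gives (iii).

(iv) Let $u$ be a unit eigenvector of $G_i$ with eigenvalue $\lambda$. By \eqref{eq.white}, $\lambda=\mu[(u^\top Y_i)^2\sech h_i]$, and $(u^\top Y_i)^2$ is a probability density with respect to $\mu$. Jensen's inequality gives $\lambda^{-2}\le\mu[(u^\top Y_i)^2\cosh^2h_i]$. Summing over an orthonormal eigenbasis, $\tr(G_i^{-2})\le\mu[\|Y_i\|^2\cosh^2h_i]$. Now use (iii) and $\kappa_j^{-1}\le\mu[\cosh^2h_j]$.
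\end{proof}

\begin{rmk}\label{rmk.tools}
We record the facts used repeatedly in the proofs of the upper bounds. The exponents hidden in $\prec$ do not depend on $C_1$ and $C_2$, which are chosen last. The index $i$ is dropped when one row is considered.

On $\mathcal D$ we have $L\prec1$ and $\kappa_j\ge e^{-2B}/2$. So Lemma~\ref{lem.var}(iii) gives $\|Y\|^2\prec p$, and hence $\|Y\|^2\le n$ by Assumption~\ref{ass1}(iii). For a unit vector $u$, \eqref{eq.white} then gives $1\ge u^\top Gu\ge e^{-B}(1-n\mu(N_0))$. Altogether, on $\mathcal D$,
\begin{equation}\label{eq.basic}
L\prec1,\quad\kappa_j^{-1}\prec1,\quad\max_x\|Y(x)\|^2\prec p,\quad\|G\|\le1,\quad\|G^{-1}\|\prec1,\quad\max_{x\notin N_0}w(x)\prec1 .
\end{equation}

The matrix Bernstein inequality \citep[Theorem~1.6]{tropp2012} states that independent centered $d_1\times d_2$ matrices $S_t$ with $\|S_t\|\le R$ satisfy
\[
P\Big(\Big\|\sum_tS_t\Big\|\ge u\Big)\le(d_1+d_2)\exp\Big(-\frac{u^2/2}{s^2+Ru/3}\Big),
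\]
where $s^2$ is the larger of $\|\sum_tES_tS_t^\top\|$ and $\|\sum_tES_t^\top S_t\|$. Let $f$ be a matrix-valued function with at most $p$ rows and columns, and let $N\subset\cube$, both independent of the $k$th subsample given $J$. Put $f^\circ=f\ind_{N^c}$. If $\|f^\circ\|\le R$ and both $\|\mu[f^\circ f^{\circ\top}]\|$ and $\|\mu[f^{\circ\top}f^\circ]\|$ are at most $v$, then, with conditional probability at least $1-n^{-13}$,
\begin{equation}\label{eq.bern}
\|(\hat\mu_k-\mu)[f^\circ]\|\prec\sqrt{v/n}+R/n .
\end{equation}
We only use sets with $\mu(N)\le2n^{-10}$. With probability at least $1-2n^{-9}$ the subsample avoids $N$, and then $\hat\mu_k[f]=\hat\mu_k[f^\circ]$ for all $f$. Moreover, since $\mu[w^2]=1$,
\begin{equation}\label{eq.trunc}
\|f\|\prec pw\quad\text{implies}\quad\mu[\|f\|\ind_N]\prec p\,\mu(N)^{1/2}\prec n^{-4}.
\end{equation}
\end{rmk}

\begin{proof}[Proof of Theorem~\ref{thm.reg}]
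Fix $J$ in $\mathcal D$. Apply \eqref{eq.bern} and \eqref{eq.trunc} with $N=N_0$ to $wY$, to $wYY^\top$ and to the entries of $wZ$. By \eqref{eq.white} and \eqref{eq.basic}, we may take $v,R\prec p$ in the first two cases and $v,R\prec1$ in the third. Hence, with probability at least $1-C/n$, the first subsample avoids $N_0$ and, for all rows,
\begin{equation}\label{eq.event}
\|\hat\mu_1[wY]\|\prec\rho,\qquad\|\hat\mu_1[wYY^\top]-G\|\prec\rho,\qquad\|\hat\mu_1[wZ]\|_\infty\prec n^{-1/2}.
\end{equation}
On this event $\theta$ is feasible in \eqref{eq.reg}, and $\hat\mu_1[wYY^\top]\succeq G/2$ by Assumption~\ref{ass1}(iii).

Let $\vartheta$ be any feasible point whose objective value is at most that of $\theta$, and put $\delta=\Sigma^{1/2}(\vartheta-\theta)$. Then $|\delta^\top Y|\le2B+1$ on the first subsample. The function $\phi(u)=e^{-u}-1+u$ satisfies $\phi(u)\ge e^{-|u|}u^2/2$. Therefore
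\[
0\ge\hat\mu_1\big[w(e^{-\delta^\top Y}-1)\big]=-\delta^\top\hat\mu_1[wY]+\hat\mu_1[w\phi(\delta^\top Y)]\ge-\delta^\top\hat\mu_1[wY]+\tfrac14e^{-2B-1}\delta^\top G\delta .
\]
By \eqref{eq.basic}, this gives
\begin{equation}\label{eq.ineq}
\|\delta\|^2\prec\delta^\top\hat\mu_1[wY]=(\vartheta-\theta)^\top\hat\mu_1[wZ],
\end{equation}
so $\|\delta\|\prec\rho$. Since $\|\delta\|^2=\mu[((\vartheta-\theta)^\top W)^2]$, Lemma~\ref{lem.var}(i) and \eqref{eq.basic} also give
\begin{equation}\label{eq.l2}
\sum_{j\ne i}(\vartheta_j-J_{ij})^2\prec\|\delta\|^2 .
\end{equation}
Take $\vartheta=\hat\theta^{(re)}$ and use Lemma~\ref{lem.dis}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.exact}]
Work on the event of the preceding proof. We show by induction that $\sum_{j\ne i}|u_j^{(k)}-J_{ij}|\le d_k$. This is clear for $k=0$. Suppose that it holds for some $k$ with $d_k\ge2a$, and let $\vartheta$ be the solution at step $k$. Then $\theta$ is feasible, so \eqref{eq.ineq} and \eqref{eq.l2} apply. We have $\sum_{j\ne i}|\vartheta_j-J_{ij}|\le2d_k$ and
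\[
|\vartheta_i-b_i|\le\big|\mu[(\vartheta-\theta)^\top W]\big|+2d_k\le\|\delta\|+2d_k .
\]
By \eqref{eq.event} and \eqref{eq.ineq}, $\|\delta\|^2\prec(d_k+\|\delta\|)/\sqrt n$. Hence $\|\delta\|^2\prec d_k/\sqrt n+1/n\prec d_k/\sqrt n$. An entry is rounded wrongly only if $|\vartheta_j-J_{ij}|\ge a$. Thus
\[
\sum_{j\ne i}|u_j^{(k+1)}-J_{ij}|\le\frac2a\sum_{j\ne i}(\vartheta_j-J_{ij})^2\prec\frac{d_k}{a\sqrt n}\prec\rho\,d_k ,
\]
and the left side is at most $d_k/2$ by Assumption~\ref{ass1}(iii). Once $d_k<2a$, no entry can be wrong.

For the converse we may condition on any auxiliary randomness. An estimator then takes at most $2^{np}$ values, while $J$ is uniform on a set of size $2^{p(p-1)/2}$. Success with probability $1/2$ forces $np\ge p(p-1)/2-1$, and so $n\ge p/2-1$.
\end{proof}

The norm bound of Theorem~\ref{thm.reg} gives only $|\delta^\top Y(x)|\prec\sqrt p\,\rho$. The next lemma gains the factor $\sqrt p$ outside a set of negligible probability.

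\begin{lem}\label{lem.pilot}
Let Assumptions~\ref{ass1} and~\ref{ass2} hold and fix $J$ in $\mathcal D$. With probability at least $1-C/n$ over the first subsample, there is a set $N\supset N_0$, determined by $J$ and this subsample, such that $\mu(N)\le2n^{-10}$ and, for all $i$,
\[
\|\delta_i\|\prec\rho,\qquad\max_x|\delta_i^\top Y_i(x)|\le1,\qquad\max_{x\notin N}|\delta_i^\top Y_i(x)|\prec\rho .
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem.pilot}]
Work on the event in the proof of Theorem~\ref{thm.reg}. Then $\max_x|\delta^\top Y|\prec p/\sqrt n$, so this maximum is at most $1/2$ by Assumption~\ref{ass2}. No constraint in \eqref{eq.reg} is therefore active. With $\bar g=\hat\mu_1[wY\ind_{N_0^c}]$, the first order condition reads
\[
0=\bar g-\hat\mu_1[wYY^\top]\delta+\hat\mu_1[wY\phi(\delta^\top Y)].
\]
Let $s=\max_{t\le m}|\delta^\top Y(X_t)|$. Since $\phi(u)\le u^2$ for $|u|\le1$, the Cauchy--Schwarz inequality bounds the norm of the last term by $s\|\hat\mu_1[wYY^\top]\|\|\delta\|\prec s\rho$. With \eqref{eq.event} we obtain $\|\delta-G^{-1}\bar g\|\prec\rho(\rho+s)$. Using $\|Y\|\rho\prec p/\sqrt n$ and Assumption~\ref{ass2} again,
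\begin{equation}\label{eq.self}
|\delta^\top Y(x)|\le|Y(x)^\top G^{-1}\bar g|+(\rho+s)/2\quad\text{for all }x.
\end{equation}

For fixed $x$, the function $f=w\,Y(x)^\top G^{-1}Y$ has mean zero and satisfies \eqref{eq.bern} with $v,R\prec p$. By \eqref{eq.trunc} there is thus a nonrandom $s_0\prec\rho$ such that $|Y(x)^\top G^{-1}\bar g|>s_0$ has probability at most $n^{-13}$, for each $x$ and each row. Let $N_1$ be the set of $x$ for which this inequality holds in some row. Then $E_J\mu(N_1)\le n^{-12}$, so $\mu(N_1)\le n^{-10}$ with probability at least $1-n^{-2}$.

For $x=X_t$ with $t\le m$, the $t$th summand of $Y(x)^\top G^{-1}\bar g$ is $\prec p/n\le\rho$ in absolute value. The other summands are independent given $X_t$ and are bounded as before. A union bound gives $\max_{t\le m}|Y(X_t)^\top G^{-1}\bar g|\prec\rho$ for all rows, with probability at least $1-1/n$. Taking the maximum of \eqref{eq.self} over the subsample yields $s\prec\rho$. Now \eqref{eq.self} proves the claim with $N=N_0\cup N_1$.
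\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.exp}]
Fix $J$ in $\mathcal D$ and a first subsample as in Lemma~\ref{lem.pilot}. Then $\hat w=we^{-\delta^\top Y}\le ew$. By \eqref{eq.odd},
\[
\tilde g:=\mu[\hat wY]=-\mu[wY\sinh(\delta^\top Y)],\qquad\tilde G:=\mu[\hat wYY^\top]=\mu[wYY^\top\cosh(\delta^\top Y)].
\]
For $|u|\le1$ we have $\cosh u-1\le u^2$ and $|\sinh u-u|\le|u|^3$. Outside $N$ we use $(\delta^\top Y)^2\prec\rho^2$, together with $\mu[w|u^\top Y||\delta^\top Y|]\le\|\delta\|$ for unit vectors $u$. On $N$ we use \eqref{eq.trunc}. This gives
\begin{equation}\label{eq.pop}
\|\tilde G-G\|\prec\rho^2,\qquad\|\tilde g+G\delta\|\prec\rho^3 .
\end{equation}
By \eqref{eq.bern} with $v,R\prec p$ and by \eqref{eq.trunc}, with probability at least $1-C/n$ the second and third subsamples avoid $N$ and $\|\hat G-\tilde G\|\prec\rho$ for all rows. Let $\mathcal G$ be the intersection of this event with $\mathcal D$ and the event of Lemma~\ref{lem.pilot}. Then $P(\mathcal G)\ge1-C/n$. On $\mathcal G$ the matrix $\hat G$ is invertible, with
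\begin{equation}\label{eq.inv}
\|\hat G^{-1}\|\prec1,\qquad\|\hat G^{-1}-G^{-1}\|\prec\rho .
\end{equation}
By \eqref{eq.de},
\[
\Sigma^{1/2}(\hat\theta^{(de)}-\theta)=(\hat\mu_3-\mu)[\hat w\hat G^{-1}Y]+\hat G^{-1}\big\{(\hat G-\tilde G)\delta+(\tilde G-G)\delta+(G\delta+\tilde g)\big\}.
\]
The first term is the sum of the first two terms in the theorem. By \eqref{eq.pop} and \eqref{eq.inv}, the rest equals $G^{-1}(\hat G-\tilde G)\delta$, which is the third term in the theorem, plus a vector of norm $\prec\rho^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.resp}]
Let $\mathcal G$ and $N$ be as in the preceding proof. Fix $x,y$ and put $a_i=\Sigma_i^{-1/2}c_i(x,y)$. We begin with the variance. Lemma~\ref{lem.var}(ii), applied to $g_i=c_i(x,y)^\top\Gamma_i^{-1}W_i$, gives for every $J$
\begin{equation}\label{eq.sigma}
\sigma^2(x,y)\le L\sum_i\|G_i^{-1}a_i\|^2\le2L\sum_i\big(\|G_i^{-1}Y_i(x)\|^2+\|G_i^{-1}Y_i(y)\|^2\big).
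\end{equation}
With \eqref{eq.basic} this proves (ii). Since $\mu[Y_iY_i^\top]=I_p$, Lemma~\ref{lem.var}(iv) gives
\[
E_J\sigma^2(X,X')\le4L\sum_i\tr(G_i^{-2})\le4L^2Q^2 .
\]
By Jensen's inequality and Lemma~\ref{lem.dis}, $EQ^4\le p^4\max_jE\mu[\cosh^8h_j]\le Cp^4$ and $EL^4\le C$. Hence $E\sigma^2(X,X')\le Cp^2$.

It remains to prove (i). Define
\[
f_1=\sum_iw_ia_i^\top G_i^{-1}Y_i,\quad
f_2=\sum_ia_i^\top(\hat w_i\hat G_i^{-1}-w_iG_i^{-1})Y_i,\quad
f_3=\sum_i\hat w_i(\delta_i^\top Y_i)a_i^\top G_i^{-1}Y_i .
\]
Let $f_k^\circ=f_k\ind_{N^c}$, and put
\[
S_1=(\hat\mu_3-\mu)[f_1^\circ],\qquad S_2=(\hat\mu_3-\mu)[f_2^\circ],\qquad S_3=(\hat\mu_2-\mu)[f_3^\circ].
\]
On $\mathcal G$ we have $\|a_i\|\prec\sqrt p$, and the $i$th summand of each $f_k$ is $\prec pw_i$ in absolute value. Theorem~\ref{thm.exp} and \eqref{eq.trunc} therefore give
\[
D(x,y)=S_1+S_2+S_3+S_4,\qquad|S_4|\prec p^{3/2}\rho^3+pn^{-4}\prec(p/\sqrt n)^3 .
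\]
By Assumption~\ref{ass2}, $|S_4|\le p/\sqrt n$. Also $|f_k^\circ|\prec p^2$ for $k=1,2,3$, and $v_1:=\mu[(f_1^\circ)^2]\le\sigma^2(x,y)$. The $i$th summand of $f_2$ equals
\[
\hat w_i\,a_i^\top(\hat G_i^{-1}-G_i^{-1})Y_i+w_i\big(e^{-\delta_i^\top Y_i}-1\big)a_i^\top G_i^{-1}Y_i .
\]
Recall from \eqref{eq.white} that $\mu[w_i^2(u^\top Y_i)^2]=\|u\|^2$ for all $u$. By \eqref{eq.inv} and Lemma~\ref{lem.pilot}, this summand, restricted to $N^c$, has $L^2(\mu)$-norm $\prec\sqrt p\,\rho$. The same holds for the summands of $f_3$. By the triangle inequality, $v_k:=\mu[(f_k^\circ)^2]\prec p^3\rho^2=p^4/n$ for $k=2,3$. So $v_2,v_3\le p^2$ by Assumption~\ref{ass2}.

For $S_3$, condition on $J$ and the first subsample. For $S_1$ and $S_2$, condition on the second subsample as well. In each case the bounds on $f_k^\circ$ use only those requirements of $\mathcal G$ that concern the conditioning variables. We drop the other requirements, which is allowed because $\cosh-1\ge0$. Conditionally, $S_k$ is an average of $m$ independent centered variables with variance at most $v_k$. The condition $n\ge\tau^2p^2\ell_n^{C_2}$ ensures that $8\tau\max|f_k^\circ|\le m$ and $16\tau^2v_k\le m$. From $e^u\le1+u+u^2$ for $|u|\le1$, the conditional mean of $\cosh(4\tau S_k)-1$ is at most
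\[
\exp(16\tau^2v_k/m)-1\le32\tau^2v_k/m .
\]
Moreover, $\cosh(4\tau S_4)-1\le16\tau^2p^2/n$ on $\mathcal G$. By convexity, $\cosh(\tau D)\le\frac14\sum_{k=1}^4\cosh(4\tau S_k)$, and (i) follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm.main} and~\ref{thm.int}]
Put $\nu=\mu_{\tau,V}$ and $D=D(\cdot,X_n)$. Then $\hat\mu_{\tau,V}=\nu e^{\tau D}/\nu[e^{\tau D}]$, and
\[
\KL(\nu\,\|\,\hat\mu_{\tau,V})=\log\nu[e^{\tau D}]-\nu[\tau D]\le\nu[e^{\tau D}-1-\tau D]\le2\nu[\cosh(\tau D)-1].
\]
Given $J$, the measure $\nu$ is fixed and $X_n$ is independent of the three subsamples. Theorem~\ref{thm.resp}(i) thus gives
\[
E_J\big[\ind_{\mathcal G}\KL(\nu\,\|\,\hat\mu_{\tau,V})\big]\le\ind_{\mathcal D}\,\frac{C\tau^2}{n}\Big(p^2+\sum_{x,y}\nu(x)\mu(y)\sigma^2(x,y)\Big).
\]
By \eqref{eq.sigma} and \eqref{eq.basic}, the right side is $\prec\tau^2p^2/n$ for every $V$. For $\tau=1$ and $V=0$ we have $\nu=\mu$, and its expectation is at most $Cp^2/n$ by the last statement of Theorem~\ref{thm.resp}. In both cases, Pinsker's and Jensen's inequalities give $E\,\TV\le(E[\ind_{\mathcal G}\KL]/2)^{1/2}+P(\mathcal G^c)$, which completes the proof.
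\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.lower}]
We integrate by parts in $J$, as in the proof of the van Trees inequality \citep{gill1995}, along a direction built from the residuals of an additional configuration. We may assume that $\hat\nu$ is not randomized. Let $X_0$ be a further draw from $\mu$, independent of the data given $J$, and put
\[
F=\log\mu(X_0)-\log\hat\nu(X_0)\in(-\infty,\infty].
\]
For any $\omega\in(0,1]$,
\begin{equation}\label{eq.tvF}
2E\,\TV(\mu,\hat\nu)=E|e^{-F}-1|\ge\tfrac12E\min(1,|F|)\ge\tfrac\omega2E\min(1,|F|/\omega).
\end{equation}
In this proof $\xi$ stands for $\xi(X_0)$. Let $m_{ij}=\mu[x_ix_j]$ and
\[
A(x)=\sum_{i<j}\xi_i\xi_j(x_ix_j-m_{ij})=\frac12\Big\{(\xi^\top x)^2-\sum_z\mu(z)(\xi^\top z)^2\Big\}.
\]
Since $|\xi_i|\le2$, we have $|A|\le2p^2$.

The joint density $q$ of $(J,X_0,\dots,X_n)$ satisfies
\[
\frac{\partial\log q}{\partial J_{ij}}=-\frac{p}{\beta^2}J_{ij}+\sum_{t=0}^n(X_{t,i}X_{t,j}-m_{ij}).
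\]
For fixed configurations, $\hat\nu$ does not depend on $J$. Hence $\partial F/\partial J_{ij}=X_{0,i}X_{0,j}-m_{ij}$ whenever $F$ is finite. Let $\varphi(u)=\omega\tanh(u/\omega)$, with $\varphi(\infty)=\omega$ and $\varphi'(\infty)=0$. For fixed configurations, $\varphi(F)\xi_i\xi_jq$ is smooth in $J$, and it and its derivatives have Gaussian decay. Its derivative with respect to $J_{ij}$ therefore integrates to zero. Summing over the configurations and over $i<j$ gives
\begin{equation}\label{eq.parts}
E[\varphi'(F)A(X_0)]=-E[\varphi(F)T],\qquad
T=\sum_{i<j}\frac{\partial(\xi_i\xi_j)}{\partial J_{ij}}-\frac{p}{2\beta^2}\xi^\top J\xi+\sum_{t=0}^nA(X_t).
\end{equation}

We first bound $T$. Each derivative in its first sum is at most $4$ in absolute value, and $|\xi^\top J\xi|\le4p\|J\|$. Given $J$ and $X_0$, the variables $A(X_1),\dots,A(X_n)$ are independent and centered. Conditioning on $J$ and $X_1$ and applying Lemma~\ref{lem.var}(i) with $v=X_1$, we get
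\[
EA(X_1)^2\le\tfrac14E(\xi^\top X_1)^4\le p^2EL .
\]
With Lemma~\ref{lem.dis} this yields $E|T|\le C'p(p+\sqrt n)$ for a constant $C'=C'(\beta,\gamma)$.

Next we bound $EA(X_0)$ from below. We have $E_J[\xi^\top X_0]=\sum_j\kappa_j$, and $E\kappa_j\ge1/E\mu[\cosh^2h_j]\ge c$ by Jensen's inequality and Lemma~\ref{lem.dis}. By Lemma~\ref{lem.var}(i), $E(\xi^\top X_1)^2\le pEL$. Hence
\[
EA(X_0)=\tfrac12E(\xi^\top X_0)^2-\tfrac12E(\xi^\top X_1)^2\ge\tfrac12(c^2p^2-Cp)\ge c'p^2
\]
for $p\ge p_0$ and a constant $c'=c'(\beta,\gamma)>0$.

Finally, $|\varphi|\le\omega$ and $0\le1-\varphi'(u)\le\min(1,|u|/\omega)$. So \eqref{eq.parts} gives
\[
c'p^2\le EA(X_0)\le C'\omega p(p+\sqrt n)+2p^2E\min(1,|F|/\omega).
\]
Choose $\omega=\min\{1,c'/(2C')\}\,p/(p+\sqrt n)$. Then $E\min(1,|F|/\omega)\ge c'/4$, and \eqref{eq.tvF} gives $E\,\TV(\mu,\hat\nu)\ge c'\omega/16$.
\end{proof}

\begin{thebibliography}{99}

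\bibitem[Anari et~al.(2024)]{anari2024}
Anari, N., Jain, V., Koehler, F., Pham, H.~T., and Vuong, T.-D. (2024).
\newblock Universality of spectral independence with applications to fast mixing in spin glasses.
\newblock In {\em ACM-SIAM Symposium on Discrete Algorithms}.

\bibitem[Bresler(2015)]{bresler2015}
Bresler, G. (2015).
\newblock Efficiently learning Ising models on arbitrary graphs.
\newblock In {\em ACM Symposium on Theory of Computing}. arXiv:1411.6156.

\bibitem[Chandrasekaran and Klivans(2025)]{chandrasekaran2025}
Chandrasekaran, G. and Klivans, A. (2025).
\newblock Learning the Sherrington-Kirkpatrick model even at low temperature.
\newblock In {\em ACM Symposium on Theory of Computing}. arXiv:2411.11174.

\bibitem[Chatterjee(2007)]{chatterjee2007}
Chatterjee, S. (2007).
\newblock Estimation in spin glasses: A first step.
\newblock {\em The Annals of Statistics}, 35(5):1931--1946.

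\bibitem[Daskalakis et~al.(2025)]{daskalakis2025}
Daskalakis, C., Kandiros, V., and Yao, R. (2025).
\newblock Estimating Ising models in total variation distance.
\newblock arXiv preprint.

\bibitem[Devroye et~al.(2020)]{devroye2020}
Devroye, L., Mehrabian, A., and Reddad, T. (2020).
\newblock The minimax learning rates of normal and Ising undirected graphical models.
\newblock {\em Electronic Journal of Statistics}, 14(1):2338--2361.

\bibitem[Gaitonde and Mossel(2024)]{gaitonde2024}
Gaitonde, J. and Mossel, E. (2024).
\newblock A unified approach to learning Ising models: Beyond independence and bounded width.
\newblock In {\em ACM Symposium on Theory of Computing}, pages 503--514.

\bibitem[Gill and Levit(1995)]{gill1995}
Gill, R.~D. and Levit, B.~Y. (1995).
\newblock Applications of the van Trees inequality: A Bayesian Cram\'er--Rao bound.
\newblock {\em Bernoulli}, 1:59--79.

\bibitem[Klivans and Meka(2017)]{klivans2017}
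Klivans, A. and Meka, R. (2017).
\newblock Learning graphical models using multiplicative weights.
\newblock In {\em IEEE Symposium on Foundations of Computer Science}.

\bibitem[Krampe et~al.(2023)]{krampe2023}
Krampe, J., Paparoditis, E., and Trenkler, C. (2023).
\newblock Structural inference in sparse high-dimensional vector autoregressions.
\newblock {\em Journal of Econometrics}, 234(1):276--300.

\bibitem[Lokhov et~al.(2018)]{lokhov2018}
Lokhov, A.~Y., Vuffray, M., Misra, S., and Chertkov, M. (2018).
\newblock Optimal structure and parameter learning of Ising models.
\newblock {\em Science Advances}, 4(3). arXiv:1612.05024.

\bibitem[Newey and Robins(2018)]{newey2018}
Newey, W.~K. and Robins, J.~M. (2018).
\newblock Cross-fitting and fast remainder rates for semiparametric estimation.
\newblock arXiv:1801.09138.

\bibitem[Risteski and Vuong(2026)]{risteski2026}
Risteski, A. and Vuong, T.-D. (2026).
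\newblock A computational phase transition for learning-to-sample from Ising models.
\newblock arXiv:2605.24752.

\bibitem[Sherrington and Kirkpatrick(1975)]{sk1975}
Sherrington, D. and Kirkpatrick, S. (1975).
\newblock Solvable model of a spin-glass.
\newblock {\em Physical Review Letters}, 35(26):1792--1796.

\bibitem[Tropp(2012)]{tropp2012}
Tropp, J.~A. (2012).
\newblock User-friendly tail bounds for sums of random matrices.
\newblock {\em Foundations of Computational Mathematics}, 12(4):389--434.

\bibitem[Vuffray et~al.(2016)]{vuffray2016}
Vuffray, M., Misra, S., Lokhov, A.~Y., and Chertkov, M. (2016).
\newblock Interaction screening: Efficient and sample-optimal learning of Ising models.
\newblock In {\em Advances in Neural Information Processing Systems}.

\bibitem[Wu et~al.(2019)]{wu2019}
Wu, S., Sanghavi, S., and Dimakis, A.~G. (2019).
\newblock Sparse logistic regression learns all discrete pairwise graphical models.
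\newblock In {\em Advances in Neural Information Processing Systems}. arXiv:1810.11905.

\end{thebibliography}

\end{document}
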